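**Coinvariants of Iwasawa modules under arbitrary open subgroups**

Claude

*Autonomous unpublished manuscript*

In this paper we estimate the coinvariants $M_H$ of a finitely generated module $M$ over the Iwasawa algebra of a compact $p$-adic Lie group $G$, as $H$ runs through all open subgroups of $G$. For principal congruence subgroups there is an asymptotic formula with a power saving, due to Harris ([Har]). It underlies the bounds of Calegari and Emerton for cohomological automorphic forms ([CE]) and the results of [BLLS] on Betti numbers in $p$-adic analytic towers. But it gives no saving for subgroups like $\Gamma_0(p^n)$, which do not shrink to the identity. Marshall ([Mar]) obtained a saving for $SL_2(\mathbb Z_p)^t$ and its subgroups of matrices which are diagonal modulo $p^n$. Hu ([Hu]) improved it for modules with a compatible action of $GL_2(\mathbb Q_p)^t$. Both arguments are specific to $SL_2$, and as far as we know the problem has remained open in higher rank.

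We solve it for all semisimple groups and all open subgroups. Suppose, for example, that $G$ has a simple Lie algebra of dimension $d$ and no nontrivial finite normal subgroup. Then, with coefficients in either $\mathbb F_p$ or $\mathbb Q_p$,
$$\dim M_H=\operatorname{rank}(M)\,[G:H]+O\big([G:H]^{1-\delta}\big),$$
where $\delta>0$ depends only on $d$. The estimate is uniform in twists by representations of $H$, and it also controls the multiplicity of each individual irreducible smooth representation of $G$. For groups which are not semisimple we determine exactly along which closed subgroups there is such a saving.

As a consequence the rational and the mod $p$ Betti numbers of all intermediate coverings in the corresponding towers satisfy an asymptotic formula with a power saving. For an almost simple $\mathbb Q$-group as in Section 4 without discrete series we obtain a power saving for the multiplicities of cohomological cusp forms at every $p$-power level. This includes $\Gamma_0(p^n)\subseteq SL_N(\mathbb Z)$ for $N\ge3$. Analytic methods yield limit multiplicities for very general sequences of subgroups, and power savings for nontempered representations ([SX], [A+], [FL]). They are not known to yield a power saving for tempered ones. For the different problem of growing weight on $SL_2$ we refer to [Fu].

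The proof passes back and forth between characteristic $p$ and characteristic zero. We lift a permutation module to characteristic zero, change the lattice by a Fourier transform, and reduce again. Roughly, this replaces a homogeneous space modulo $p^{2r}$ by its cotangent bundle modulo $p^r$. A determinant shows that the change costs only a factor $O(r)$. After at most $d$ such steps the action is almost free, and Harris' estimate applies. The description of characters by linear forms is that of Howe ([How]). Reducing a cyclotomic Fourier matrix modulo $p$ is also a step in Arsovski's work on the Kakeya problem ([Ars]).

Our general exponent $\delta$ is very small, and our constants depend on $p$. In the last section we return to Marshall's subgroups and obtain the optimal exponent for every torsion module.

**1. Changing the lattice**

Let $K$ be a uniform pro-$p$ group of dimension $d\ge1$, let $\mathfrak k$ be its Lie algebra over $\mathbb Z_p$, and let $\log:K\to\mathfrak k$ be the usual bijection. We have $[\mathfrak k,\mathfrak k]\subseteq p\mathfrak k$, and $[\mathfrak k,\mathfrak k]\subseteq4\mathfrak k$ if $p=2$. The normal subgroup $K_n:=\exp(p^n\mathfrak k)$ has index $p^{dn}$. We use the following standard facts ([DDMS] Chap. 4, 7, and 9).

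1) $\log(gK_n)=\log g+p^n\mathfrak k$ for any $g\in K$.

2) The logarithm induces a group isomorphism $K_r/K_{2r}\cong p^r\mathfrak k/p^{2r}\mathfrak k$.

3) Conjugation by $\exp x$ acts on $\mathfrak k$ as $e^{\operatorname{ad}x}$. Moreover $e^{\operatorname{ad}x}-1=\operatorname{ad}x\circ u$, where $u=\sum_{i\ge0}(\operatorname{ad}x)^i/(i+1)!$ is congruent to $1$ modulo $p$.

4) The graded ring of $\mathbb F_p[[K]]$ for the powers of the augmentation ideal is the polynomial ring in the symbols $X_i$ of $g_i-1$, where $g_1,\dots,g_d$ generate $K$. The rings $\mathbb F_p[[K]]$ and $\mathbb Z_p[[K]]$ are noetherian domains.

Throughout, $k$ is $\mathbb F_p$ or $\mathbb Q_p$, and $\mathbb Q_p[[K]]$ means $\mathbb Q_p\otimes\mathbb Z_p[[K]]$. A *coefficient module* for an open subgroup $H$ is a finite dimensional continuous representation $V$ of $H$ over a finite extension of $k$. Dimensions are taken over that extension. We write $\operatorname{Hom}_H$ for $k[[H]]$-linear maps, so that $\dim M_H=\dim\operatorname{Hom}_H(M,k)$.

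For $0\ne f\in\mathbb F_p[[K]]$ and $H\subseteq K$ open we put
$$c_f(H):=\frac{\dim\ker\big(f\mid\mathbb F_p[K/H]\big)}{[K:H]}\le1 .$$
This number depends only on the conjugacy class of $H$.

**Lemma 1.1:** *Let $M$ be a finitely generated torsion $k[[K]]$-module. There are nonzero $f_1,\dots,f_m\in\mathbb F_p[[K]]$ such that, for every open $H\subseteq K$ and every coefficient module $V$,*
$$\dim\operatorname{Hom}_H(M,V)\le\dim V\cdot[K:H]\cdot\sum_ic_{f_i}(H).$$

Proof: Choose generators of $M$, and for each of them a nonzero element $\tilde f_i$ which annihilates it. If $k=\mathbb Q_p$ we scale $\tilde f_i$ so that it lies in $\mathbb Z_p[[K]]$ and has nonzero reduction $f_i$. Otherwise we put $f_i:=\tilde f_i$. Evaluation at the generators embeds $\operatorname{Hom}_H(M,V)=\operatorname{Hom}_K(M,\operatorname{Ind}_H^KV)$ into $\bigoplus_i\ker(\tilde f_i\mid\operatorname{Ind}_H^KV)$.

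Reducing an $H$-stable lattice can only increase the dimensions of these kernels, so we may assume that $V$ has characteristic $p$. Since $H$ is pro-$p$, all composition factors of $V$ are trivial. Hence $\operatorname{Ind}_H^KV$ has a filtration whose $\dim V$ quotients are scalar extensions of $\mathbb F_p[K/H]$. The dimension of a kernel is subadditive in filtrations. ∎

We now fix $f\neq0$, write $c:=c_f$, and let $D$ be the degree of the symbol of $f$. The second part of the next lemma is Harris' estimate.

**Lemma 1.2:**

*i. If $H\subseteq J$ are open subgroups then $c(H)\le c(J)$;*

*ii. $c(K_n)\le Dp^{-n}$.*

Proof: i. The module $\mathbb F_p[K/H]=\operatorname{Ind}_J^K\mathbb F_p[J/H]$ has a filtration with $[J:H]$ quotients, each isomorphic to $\mathbb F_p[K/J]$.

ii. The kernel and the cokernel of $f$ on $\mathbb F_p[K/K_n]$ have the same dimension. By 4) the graded module of the cokernel is a quotient of $\mathbb F_p[X_1,\dots,X_d]/(X_1^{p^n},\dots,X_d^{p^n},\operatorname{gr}f)$. This ring is spanned by the monomials with all exponents $<p^n$ which are not divisible by the leading monomial of $\operatorname{gr}f$. There are at most $Dp^{(d-1)n}$ of them. ∎

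For an endomorphism $\varphi$ of a lattice $L$ over a discrete valuation ring, let $\nu(\varphi,L)$ be the dimension of the kernel of its reduction modulo the maximal ideal. In the following lemma it is essential that the first lattice is defined over $\mathbb Z_p$. The ramification of $O$ then plays no role.

**Lemma 1.3:** *Let $\varphi$ be an endomorphism of a finitely generated free $\mathbb Z_p$-module $L$. Let $O$ be the ring of integers in a finite extension of $\mathbb Q_p$, put $L_O:=O\otimes L$, and let $L'$ be a $\varphi$-stable $O$-lattice with $p^aL_O\subseteq L'\subseteq L_O$. Then*
$$\nu(\varphi,L)\le(a+1)\,\nu(\varphi,L').$$

Proof: Normalize the valuation by $v(p)=1$. With respect to a suitable pair of bases of $L'$ the map $\varphi$ is diagonal, with entries $s_i$ of which exactly $\nu(\varphi,L')$ are nonunits. Let $\varepsilon$ be diagonal in the same bases, with entry $p^{a+1}$ where $v(s_i)>a+1$ and entry $0$ elsewhere. Then
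$$v(\det(\varphi+\varepsilon))\le(a+1)\,\nu(\varphi,L').$$
On the other hand $\varepsilon L_O\subseteq p^{-a}\varepsilon L'\subseteq pL_O$. There is a basis of $L$ of which $\nu(\varphi,L)$ members are sent by $\varphi$ into $pL$. These are sent by $\varphi+\varepsilon$ into $pL_O$. Hence $v(\det(\varphi+\varepsilon))\ge\nu(\varphi,L)$. ∎

Let $r\ge1$ and suppose that $H\supseteq K_{2r}$. By 2) the group $A:=K_r/(H\cap K_r)$ is abelian, is killed by $p^r$, and has order at most $p^{dr}$. Let $X$ be its character group, on which $H$ acts by conjugation. For $\chi\in X$ we denote by $H_\chi$ its stabilizer, and we put $J_\chi:=H_\chi K_r$.

**Proposition 1.4:**
$$c(H)\le(dr+1)\cdot\frac1{|X|}\sum_{\chi\in X}c(J_\chi).$$

Proof: Put $P:=HK_r$ and $O:=\mathbb Z_p[\mu_{p^r}]$. We identify $P/H$ with $A$. Then $K_r$ acts by translations and $H$ by conjugation. Let $L_0'$ be the $O$-span of the characters in the module $O^A$ of all $O$-valued functions on $A$. By Fourier inversion it contains $p^{dr}O^A$.

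The group $H$ permutes the characters, and $K_r$ multiplies each of them by roots of unity of $p$-power order. These roots of unity reduce to $1$. So $L_0'$ is $P$-stable, and its reduction is the permutation module $\mathbb F_p[X]$, in which the stabilizer of $\chi$ is $J_\chi$.

Lift $f$ to $\varphi\in\mathbb Z_p[[K]]$, and consider $L:=\mathbb Z_p[K/H]$ and $L':=\operatorname{Ind}_P^KL_0'$. We have $\nu(\varphi,L)=[K:P]\,|X|\,c(H)$. The reduction of $L'$ is the direct sum of the $\mathbb F_p[K/J_\chi]$, with $\chi$ running over representatives of the $P$-orbits. Therefore
$$\nu(\varphi,L')=[K:P]\sum_{\chi\in X}c(J_\chi).$$
Now apply Lemma 1.3 with $a=dr$. ∎

**2. Thin subgroups**

In order to iterate Prop. 1.4 we keep track of the linear equations which a subgroup satisfies. The Lie algebra $\mathfrak k$ acts on $\mathfrak k^*:=\operatorname{Hom}(\mathfrak k,\mathbb Z_p)$ by $(y\lambda)(x):=\lambda([x,y])$. For an open subgroup $H$ and $n\ge0$ we put
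$$H^\perp(n):=\{\lambda\in\mathfrak k^*:\lambda(\log h)\in p^n\mathbb Z_p\text{ for all }h\in H\}.$$
This $\mathbb Z_p$-module contains $p^n\mathfrak k^*$ and grows as $n$ decreases. By 1) it does not change if we replace $H$ by $HK_n$.

**Definition:** *Let $n,e\ge0$ be integers. The subgroup $H$ is called $(n,e)$-thin if the $\mathfrak k$-submodule of $\mathfrak k^*$ generated by $H^\perp(n)$ contains $p^e\mathfrak k^*$.*

In the situation of Prop. 1.4 we fix a primitive $p^r$-th root of unity $\zeta$. By 2) the characters of $K_r/K_{2r}$ are the maps $\exp(p^rx)\mapsto\zeta^{\lambda(x)}$ with $\lambda\in\mathfrak k^*/p^r\mathfrak k^*$. In this way we view $X$ as a subgroup of $\mathfrak k^*/p^r\mathfrak k^*$.

**Lemma 2.1:**

*i. $X$ contains the image of $H^\perp(2r)$;*

*ii. if $\lambda\in\mathfrak k^*$ represents $\chi\in X$ then $J_\chi^\perp(r)\supseteq H^\perp(2r)+\mathfrak k\lambda$.*

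Proof: i. If $\lambda\in H^\perp(2r)$ and $\exp(p^rx)\in H$ then $\lambda(x)\in p^r\mathbb Z_p$.

ii. We have $J_\chi^\perp(r)=H_\chi^\perp(r)\supseteq H^\perp(2r)$. Let $\exp x\in H_\chi$. Then $\lambda\circ(e^{\operatorname{ad}x}-1)\equiv0$ modulo $p^r$, and 3) gives $\lambda\circ\operatorname{ad}x\equiv0$ modulo $p^r$. This means that $(y\lambda)(x)\in p^r\mathbb Z_p$ for every $y\in\mathfrak k$. ∎

**Theorem 2.2:** *If $n\ge1$ and $H$ is $(n,e)$-thin then*
$$c(H)\le(D+d)\,(dn)^d\,p^{\,1+e-n/6^d}.$$

Proof: We begin with a remark from linear algebra.

$(*)$ Let $W$ be a direct summand of the $\mathbb Z_p$-module $\mathfrak k^*$, and let $N$ be a $\mathbb Z_p$-submodule with $p^eW\subseteq N\not\subseteq W+p^b\mathfrak k^*$. Then $N\supseteq p^{e+b-1}W'$ for some direct summand $W'$ with $\operatorname{rank}W'=\operatorname{rank}W+1$.

Indeed, $N$ contains an element $w_0+p^\beta w_1$ with $w_0\in W$, $\beta\le b-1$, and $w_1$ a primitive vector in a complement of $W$. It then contains $p^{e+\beta}w_1$, and we take $W':=W\oplus\mathbb Z_pw_1$.

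Fix an integer $j\ge1$. We prove the following by induction on $s=0,\dots,d$, for all $e\geq 0$ at once.

*Claim: Let $n=6^s(e+j)$. Suppose that $H$ is $(n,e)$-thin and that $H^\perp(n)\supseteq p^eW$ for a direct summand $W$ of rank $d-s$. Then $c(H)\le(D+s)(dn)^sp^{-j}$.*

If $s=0$ then $H^\perp(e+j)\supseteq p^e\mathfrak k^*$. Hence $H\subseteq K_j$, and Lemma 1.2 applies.

Let $s\ge1$. By Lemma 1.2.i we may replace $H$ by $HK_n$. Put $r:=n/2$ and $e':=3e+2j$, so that $r=6^{s-1}(e'+j)$. We call a subgroup *good* if it satisfies the hypotheses of the Claim with $(s-1,e',r)$ in place of $(s,e,n)$.

If $H^\perp(n)\not\subseteq W+p^{e+1}\mathfrak k^*$ then $H$ itself is good by $(*)$, and we are done by induction. So we assume that $H^\perp(n)\subseteq W+p^{e+1}\mathfrak k^*$. The right hand side does not contain $p^e\mathfrak k^*$. Since $H$ is thin it therefore cannot be $\mathfrak k$-stable. We thus find $y\in\mathfrak k$ and $w\in W$ with
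$$yw\notin W+p^{e+1}\mathfrak k^*.$$
As $r\ge2e+j$, there is a well defined homomorphism
$$\theta:X\longrightarrow\mathfrak k^*/(W+p^{2e+j}\mathfrak k^*),\qquad\lambda\longmapsto y\lambda .$$
By Lemma 2.1.i the class of $p^ew$ lies in $X$, and its image has order at least $p^j$. Hence $|\ker\theta|\le p^{-j}|X|$.

Let $\chi\in X\setminus\ker\theta$. By Lemma 2.1.ii the module $J_\chi^\perp(r)$ contains $H^\perp(n)$, so that $J_\chi$ is $(r,e')$-thin. The same lemma shows that this module contains $p^eW$ and is not contained in $W+p^{2e+j}\mathfrak k^*$. So $J_\chi$ is good by $(*)$. For $\chi\in\ker\theta$ we use $c(J_\chi)\le1$. Prop. 1.4 and the induction hypothesis now give
$$c(H)\le(dr+1)\big(p^{-j}+(D+s-1)(dr)^{s-1}p^{-j}\big)\le(D+s)(dn)^sp^{-j}.$$
This proves the Claim.

To deduce the theorem put $j:=\lfloor n/6^d\rfloor-e$. If $j\le0$ the asserted bound exceeds $1$. Otherwise $H$ is $(6^d(e+j),e)$-thin, and we apply the Claim with $s=d$ and $W=0$. ∎

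**Corollary 2.3:** *For a closed subgroup $S\subseteq K$ the following are equivalent:*

*i. the Lie algebra of $S$ contains no nonzero ideal of $\mathbb Q_p\otimes\mathfrak k$;*

*ii. for every finitely generated torsion $k[[K]]$-module $M$ we have, as $n\to\infty$,*
$$\dim M_{SK_n}=O\big([K:SK_n]\,n^d\,p^{-n/6^d}\big).$$

Proof: Assume i. The forms in $\mathfrak k^*$ which vanish on $\operatorname{Lie}S$ lie in $(SK_n)^\perp(n)$ for all $n$. The common kernel of the $\mathfrak k$-module which they generate is an ideal contained in $\operatorname{Lie}S$, and hence is zero. So this module contains some $p^e\mathfrak k^*$, and $SK_n$ is $(n,e)$-thin for every $n$. We conclude by Thm. 2.2 and Lemma 1.1.

Conversely, suppose that $\operatorname{Lie}S$ contains an ideal $\mathfrak a\ne0$. For large $m$ the normal subgroup $N:=\exp(p^m(\mathfrak a\cap\mathfrak k))$ lies in $S$. The torsion module $M:=k[[K/N]]$ then has $\dim M_{SK_n}=[K:SK_n]$. ∎

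**3. Semisimple groups**

In this section $G$ is a compact $p$-adic Lie group of dimension $d>0$ whose Lie algebra is a direct sum $\mathfrak g_1\oplus\dots\oplus\mathfrak g_t$ of simple Lie algebras over $\mathbb Q_p$. We fix an open normal uniform subgroup $K$ such that $\mathfrak k=\bigoplus_i\mathfrak k_i$ with $\mathfrak k_i:=\mathfrak k\cap\mathfrak g_i$. To obtain one, start with a $G$-stable lattice, take the sum of its intersections with the $\mathfrak g_i$, and multiply by a large power of $p$. We put $K^{(i)}:=\exp\mathfrak k_i$ and, for $H\subseteq G$ open,
$$\ell(H):=\min_i\,[K^{(i)}:K^{(i)}\cap H].$$
If $t=1$ then $\ell(H)\ge[G:H]/[G:K]$. If $t>1$, Cor. 2.3 shows that there can be no saving in terms of the index alone.

We first compare a subgroup with the span of its logarithms. Related comparisons are made in [FL].

**Lemma 3.1:** *Let $H\subseteq K$ be open and let $\mathfrak l$ be the $\mathbb Z_p$-span of $\log H$. Then $p^d[\mathfrak l,\mathfrak l]\subseteq\mathfrak l$ and $\exp(p^{d+2}\mathfrak l)\subseteq H$.*

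Proof: For $x\in\log H$ the operator $u:=e^{\operatorname{ad}x}-1\in p\operatorname{End}(\mathfrak k)$ preserves $\mathfrak l$. The Cayley–Hamilton theorem for $u/p$ gives $u^m\in p^{m-d+1}\mathbb Z_p[u]$ for $m\ge d$. Since $v_p(m)\le m-1$ it follows that
$$p^d\operatorname{ad}x=p^d\sum_{m\ge1}(-1)^{m-1}u^m/m\in\mathbb Z_p[u].$$
This proves the first assertion.

The lattice $\mathfrak l':=p^{d+2}\mathfrak l$ therefore satisfies $[\mathfrak l',\mathfrak l']\subseteq p^2\mathfrak l'$. So $\exp\mathfrak l'$ is a uniform subgroup whose Frattini quotient is $\mathfrak l'/p\mathfrak l'$ ([DDMS] Chap. 4 and 9). The elements $h^{p^{d+2}}$ with $h\in H$ span this quotient. Hence they generate $\exp\mathfrak l'$ topologically. ∎

**Lemma 3.2:** *There is an integer $e$, depending only on $K$, such that every open $H\subseteq K$ with $\ell(H)>p^{2d^2(n+d)}$ is $(n,e)$-thin.*

Proof: We choose $b\ge0$ with the following two properties for every $i$.

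a) There are finitely many $x_\alpha,y_\alpha\in\mathfrak k_i$ such that $\sum_\alpha\operatorname{ad}x_\alpha\operatorname{ad}y_\alpha$ is multiplication by $p^b$ on $\mathfrak k_i$.

b) For every primitive $\mu\in\mathfrak k_i^*$ the $\mathfrak k_i$-module generated by $\mathfrak k_i\mu$ contains $p^b\mathfrak k_i^*$.

Property a) can be achieved because the Casimir element of the Killing form acts as the identity on $\mathfrak g_i$. As to b), the coadjoint representation of $\mathfrak g_i$ is irreducible and nontrivial, so the module in question has finite index. By Nakayama's lemma an exponent which works for $\mu$ also works in a neighbourhood of $\mu$. Finally, the set of primitive vectors is compact.

We take $e:=2b$. Write $\lambda_i$ for the component of $\lambda\in\mathfrak k^*$ in $\mathfrak k_i^*$, and note that $\mathfrak k_i\lambda=\mathfrak k_i\lambda_i$. Suppose that $H$ is not $(n,2b)$-thin. By b) there is then an $i$ such that $\lambda_i\in p^{b+1}\mathfrak k_i^*$ for all $\lambda\in H^\perp(n)$. In particular $m:=n-b-1\ge0$. Let $\mathfrak l$ be as in Lemma 3.1. Duality modulo $p^n$ gives
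$$p^m\mathfrak k_i\subseteq\mathfrak l+p^n\mathfrak k .$$
Put $\mathfrak k':=\bigoplus_{j\ne i}\mathfrak k_j$ and $\mathfrak l_0:=\mathfrak l\cap(p^m\mathfrak k_i\oplus p^n\mathfrak k')$. The projection $\mathfrak l_0\to p^m\mathfrak k_i$ is surjective modulo $p^n\mathfrak k_i$, and hence is surjective.

Lift $p^mx_\alpha$ and $p^my_\alpha$ to $\tilde x_\alpha,\tilde y_\alpha\in\mathfrak l_0$. By Lemma 3.1 the operator
$$\Omega:=p^{2d}\sum_\alpha\operatorname{ad}\tilde x_\alpha\operatorname{ad}\tilde y_\alpha$$
preserves $\mathfrak l$. On $\mathfrak k_i$ it is multiplication by $p^a$, where $a:=2d+2m+b<2d+2n$. On $\mathfrak k'$ it is divisible by $p^{2d+2n}$. Let $\Phi$ be its characteristic polynomial on $\mathfrak k'$, of degree $d'\le d-1$. Then $\Phi(\Omega)$ vanishes on $\mathfrak k'$ and is a unit times $p^{ad'}$ on $\mathfrak k_i$. Applying it to $\mathfrak l_0$ we obtain $\mathfrak l\supseteq p^{ad'+m}\mathfrak k_i$.

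We have $ad'+m+d+2\le2d(n+d)$. So Lemma 3.1 shows that $H$ contains $\exp(p^{2d(n+d)}\mathfrak k_i)$, whence $\ell(H)\le p^{2d^2(n+d)}$. ∎

For a finitely generated $k[[G]]$-module $M$ we define $\operatorname{rank}M$ to be its rank over the noetherian domain $k[[K]]$, divided by $[G:K]$. We put
$$\delta:=\frac1{3d^2\,6^d}.$$

**Theorem 3.3:** *Let $M$ be a finitely generated $k[[G]]$-module. Assume that $\operatorname{rank}M=0$ or that $G$ has no nontrivial finite normal subgroup. Then, for all open subgroups $H\subseteq G$ and all coefficient modules $V$ for $H$,*
$$\dim\operatorname{Hom}_H(M,V)=\dim V\cdot[G:H]\cdot\big(\operatorname{rank}M+O(\ell(H)^{-\delta})\big).$$
*The implied constant depends only on $G$, $K$, and $M$.*

Proof: For open $H\subseteq K$ let $n$ be the largest integer with $p^{2d^2(n+d)}<\ell(H)$. If $n\ge1$ we combine Lemma 3.2 with Thm. 2.2. If $n\le0$ then $\ell(H)$ is bounded. Since $\delta<1/(2d^26^d)$, we obtain in both cases
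$$c_f(H)=O(\ell(H)^{-\delta})$$
for each fixed $f\ne0$. If $\operatorname{rank}M=0$ the theorem now follows from Lemma 1.1, applied to $H\cap K$.

Suppose that $G$ has no nontrivial finite normal subgroup. By a theorem of Ardakov and Brown ([AB] Thm. A) the ring $\mathbb F_p[[G]]$ is then prime. So is $\mathbb Z_p[[G]]$, as one sees by dividing by powers of $p$ and reducing. Hence $R:=k[[G]]$ is prime. It is a crossed product of $k[[K]]$ by $G/K$, so the nonzero elements of $k[[K]]$ form a left and right Ore set of regular elements in $R$. The localization $Q$ is prime and artinian, and therefore simple.

Finitely generated $Q$-modules are consequently determined by their dimension over the skew field of fractions of $k[[K]]$. With $g:=[G:K]$ and $\rho:=g\operatorname{rank}M$ we obtain $Q\otimes_RM^g\cong Q^\rho$. Clearing denominators gives $R$-linear maps $R^\rho\to M^g$ and $M^g\to R^\rho$ whose cokernels $T_1$ and $T_2$ have rank zero. For any coefficient module $W$ for $G$, left exactness of $\operatorname{Hom}$ yields
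$$-\dim\operatorname{Hom}_G(T_2,W)\le g\dim\operatorname{Hom}_G(M,W)-\rho\dim W\le\dim\operatorname{Hom}_G(T_1,W).\tag{1}$$
Take $W:=\operatorname{Ind}_H^GV$ and apply the first part to $T_1$ and $T_2$. ∎

**Corollary 3.4:** *In the situation of Thm. 3.3 assume that $k=\mathbb Q_p$ and that the Lie algebra of $G$ is simple. For all absolutely irreducible representations $\tau$ of $G$ with open kernel, over finite extensions of $\mathbb Q_p$, we have*
$$\dim\operatorname{Hom}_G(M,\tau)=\operatorname{rank}M\cdot\dim\tau+O\big((\dim\tau)^{1-\delta}\big).$$

Proof: By (1) we may assume that $\operatorname{rank}M=0$. We may also enlarge the field of coefficients. By Clifford's theorem $\tau|K$ is then a sum of absolutely irreducible representations of dimension at least $\dim\tau/[G:K]$. Finite $p$-groups are monomial, so each summand is of the form $\operatorname{Ind}_J^K\psi$ for a character $\psi$. Its dimension is $[K:J]=\ell(J)$. We apply Thm. 3.3 to each pair $(J,\psi)$ and add up. ∎

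**4. Betti numbers**

We keep the notation of the last section. Let $Y$ be a finite connected CW complex and let $\phi:\pi_1(Y)\to G$ be a homomorphism with dense image. An open subgroup $H$ determines a covering $Y_H$ of degree $[G:H]$, and a coefficient module $V$ for $H$ determines a local system on $Y_H$. Let $C_\bullet$ be the complex of finitely generated free $k[[G]]$-modules obtained by base change from the cellular chains of the universal covering of $Y$. We put $\beta_i:=\operatorname{rank}H_i(C_\bullet)$.

**Proposition 4.1:** *If $G$ has no nontrivial finite normal subgroup then, uniformly in $H$ and $V$,*
$$\dim H^i(Y_H,V)=\dim V\cdot[G:H]\cdot\big(\beta_i+O(\ell(H)^{-\delta})\big).$$

Proof: By Shapiro's lemma the cohomology in question is that of the complex $\operatorname{Hom}_H(C_\bullet,V)$. Put $M_i:=\operatorname{coker}(C_{i+1}\to C_i)$ and $h(M):=\dim\operatorname{Hom}_H(M,V)$. Then
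$$\dim H^i(Y_H,V)=h(M_i)+h(M_{i-1})-h(C_{i-1})$$
and
$$\beta_i=\operatorname{rank}M_i+\operatorname{rank}M_{i-1}-\operatorname{rank}C_{i-1}.$$
Apply Thm. 3.3 to each of the three modules. ∎

In particular $\beta_i$ is the limit of the normalized Betti numbers of the $Y_{K_n}$ over $k$. For $k=\mathbb Q_p$ and injective $\phi$, Lück's approximation theorem ([Lüc]) identifies this limit with the $i$-th $L^2$-Betti number of the universal covering of $Y$.

Now let $\mathbf G$ be a simply connected, absolutely almost simple group over a number field $F$ such that $G_\infty:=\mathbf G(F\otimes\mathbb R)$ is noncompact. Let $\Gamma\subseteq\mathbf G(F)$ be an arithmetic subgroup and $\Sigma$ a nonempty set of places above $p$. We take for $G$ the closure of $\Gamma$ in $\prod_{v\in\Sigma}\mathbf G(F_v)$. It is compact, and it is open by strong approximation. Its Lie algebra has one simple factor for each $v\in\Sigma$.

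**Corollary 4.2:** *Assume that $G_\infty$ has no discrete series, or that $2i$ differs from the dimension of its symmetric space. There is a constant $C$ such that*
$$\dim H^i(\Gamma\cap H,V)\le C\cdot\dim V\cdot[\Gamma:\Gamma\cap H]\cdot\ell(H)^{-\delta}$$
*for all open $H\subseteq G$ and all coefficient modules $V$ for $H$ of characteristic zero. If $\Sigma$ consists of one place, the right hand side is $O(\dim V\cdot[\Gamma:\Gamma\cap H]^{1-\delta})$.*

Proof: In characteristic zero, restriction to a subgroup of finite index is injective on cohomology. We may therefore replace $\Gamma$, $G$, $H$ by $\Gamma\cap K$, $K$, $H\cap K$. Then $G$ and $\Gamma$ are torsion free, and $\Gamma$ has a finite classifying space $Y$ ([BS]). Under our assumption the $i$-th $L^2$-Betti number of a cocompact lattice in $G_\infty$ vanishes ([Bor1]). The same then holds for every lattice, since the $L^2$-Betti numbers of lattices in one group are proportional ([Gab]). So $\beta_i=0$ in Prop. 4.1. ∎

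Suppose that $F=\mathbb Q$ and that $G_\infty$ has no discrete series. Every algebraic representation of $\mathbf G$, twisted by any character of $H$ of finite order, can be realized as a coefficient module. Cuspidal cohomology embeds into the full cohomology ([Bor2]). It follows that each cohomological representation of $G_\infty$, tempered or not, has multiplicity $O([\Gamma:\Gamma\cap H]^{1-\delta})$ in the space of cusp forms for $\Gamma\cap H$. This applies in particular to all congruence subgroups of $p$-power level in $SL_N(\mathbb Z)$ for $N\ge3$.

**5. An example**

Let $p\ge5$ and let $U$ be the kernel of $SL_2(\mathbb Z_p)\to SL_2(\mathbb F_p)$. It is uniform with Lie algebra $\mathfrak u=p\,\mathfrak{sl}_2(\mathbb Z_p)$, and we put $U_m:=\exp(p^m\mathfrak u)$. Let $T\subseteq U$ be the diagonal subgroup. We consider $K:=U^t$ and $S:=T^t$. For these groups Marshall obtains a saving of roughly $p^{-2n/3}$ when $p$ is large. Hu obtains $p^{-n}$, up to a power of $n$, for modules with a compatible action of $GL_2(\mathbb Q_p)^t$. Lemma 1.3 shows that no such action is needed.

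**Proposition 5.1:** *For every finitely generated torsion $k[[K]]$-module $M$ we have*
$$\dim M_{SK_n}=O\big(n\,p^{-n}\,[K:SK_n]\big).$$

Proof: By Lemma 1.1 it suffices to show that $c_f(SK_n)=O(np^{-n})$ for each $f\ne0$. Let $\varphi\in\mathbb Z_p[[K]]$ lift $f$.

We first bound the multiplicities of $T$-invariants. By the orbit method for uniform groups ([BoS]), the irreducible smooth representations $\tau$ of $U$ over $\overline{\mathbb Q}_p$ correspond to the $U$-orbits $\mathcal O$ of smooth characters of $\mathfrak u$, in such a way that
$$\operatorname{tr}\tau(g)=|\mathcal O|^{-1/2}\sum_{\xi\in\mathcal O}\xi(\log g).$$
We say that $\tau$ has level $m$ if $m$ is minimal with $\tau$ trivial on $U_m$. Suppose that $m\ge1$. The trace form identifies $\mathcal O$ with an orbit of matrices in $\mathfrak{sl}_2(\mathbb Z/p^m)$ which are nonzero modulo $p$. For such a matrix $\xi$ the map $\operatorname{ad}\xi$ has rank $2$ modulo $p$. By 1) and 3) we obtain $|\mathcal O|=p^{2(m-1)}$, so that $\dim\tau=p^{m-1}$.

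The elements of $\mathcal O$ which are trivial on $\log T$ are antidiagonal, have a unit entry, and have a prescribed determinant. There are at most $2p^m$ of them. Averaging the character over $T$ gives $\dim\tau^T\le2p$, and hence
$$p^m\dim\tau^T\le2p^2\dim\tau.\tag{2}$$
This also holds for $m=0$.

Let $L_0:=\mathbb Z_p$. For $m\ge1$ let $L_m$ be the lattice of $\mathbb Z_p$-valued functions on $U/TU_m$ modulo those on $U/TU_{m-1}$. Over $\overline{\mathbb Q}_p$ it is the sum of the $\tau$ of level $m$, each with multiplicity $\dim\tau^T$. The module $\mathbb Z_p[K/SK_n]$ has a filtration with quotients
$$L_{\mathbf m}:=L_{m_1}\otimes\dots\otimes L_{m_t},\qquad0\le m_i\le n .$$
Put $|\mathbf m|:=\sum m_i$, $\beta:=(2p^2)^t$, and $\Delta:=\prod U/U_{m_i}$, a group of order $p^{3|\mathbf m|}$. By (2) there is a $\mathbb Z_p[\Delta]$-lattice $L$ with $\mathbb Q_p\otimes L\cong\mathbb Q_p[\Delta]^\beta$ which has the sum of $p^{|\mathbf m|}$ copies of $L_{\mathbf m}$ as a direct summand.

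Let $\mathfrak M\supseteq\mathbb Z_p[\Delta]$ be a maximal order. Then $|\Delta|\,\mathfrak M\subseteq\mathbb Z_p[\Delta]$, and an $\mathfrak M$-lattice is determined up to isomorphism by its scalar extension to $\mathbb Q_p$ ([Rei] §§41 and 18). So $\mathfrak ML$ is free over $\mathfrak M$. Multiply a basis by $|\Delta|$ and let $L'$ be its $\mathbb Z_p[\Delta]$-span. Then $L'\cong\mathbb Z_p[\Delta]^\beta$ and $|\Delta|^2L\subseteq L'\subseteq L$. Lemmas 1.3 and 1.2 give
$$p^{|\mathbf m|}\,\nu(\varphi,L_{\mathbf m})\le\nu(\varphi,L)\le(6|\mathbf m|+1)\,\beta\,p^{3|\mathbf m|}\,D\,p^{-\min m_i}.$$
Finally,
$$2|\mathbf m|-\min m_i\le(2t-1)n-\sum_i(n-m_i).$$
Summing over $\mathbf m$ we obtain $\nu(\varphi,\mathbb Z_p[K/SK_n])=O(np^{(2t-1)n})$. Since $[K:SK_n]=p^{2tn}$, this is the assertion. ∎

The exponent is optimal. An element $g\ne1$ of $K$ has order at most $p^n$ on $K/SK_n$, so that $c_{g-1}(SK_n)\ge p^{-n}$.

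For other subgroups a smaller saving is unavoidable. Let $t=1$ and let $B\subseteq U$ be the upper triangular subgroup. The matrix $g=\begin{pmatrix}1&p\\0&1\end{pmatrix}$ acts on $U/BU_n=p\mathbb Z_p/p^{n+1}\mathbb Z_p$ by $z\mapsto z/(1+pz)$. It has at least $p^{n/2}$ fixed points, and so $c_{g-1}(BU_n)\ge p^{-n/2}$.

**Question:** Does Cor. 2.3 hold with $p^{-n/6^d}$ replaced by $p^{-\eta n}$ for an absolute constant $\eta>0$?
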